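\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gl}{\mathfrak l}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gr}{\mathfrak r}
\newcommand{\gt}{\mathfrak t}
\newcommand{\rb}{\bar\rho}
\newcommand{\e}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
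\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Modular Symbols and $p$-adic $L$-functions on Hilbert Hida Families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Overview}

Twisted $L$-values of elliptic modular forms detect congruences between eigenforms, and they detect crossings and ramification in Hida families. Kramer-Miller proved this in \cite{KM} and suggested that it should also hold over totally real fields. His proof rests on Manin's theorem \cite{Manin} that paths between cusps generate the homology of a modular curve. On a Hilbert modular variety the cycles that compute $L$-values lie in the middle degree, where Manin's topological argument has no known counterpart. In this article we show that these cycles do generate the middle homology at a large class of ordinary maximal ideals, over a totally real field of any degree. We then deduce the expected results on congruences and Hida families. The proof is arithmetic: we construct tamely ramified $p$-extensions with small Selmer groups, and use Iwasawa theory over these extensions to bound $L$-values.

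\subsection{Modular symbols and special values}

Let $F$ be a totally real field of degree $d$ and discriminant $D_F$, and let $p\geq 7$ be unramified in $F$. Write $q_v$ for the norm of a prime $v$. Fix $\mathbb{C}\cong\overline{\Q}_p$, with $v_p(p)=1$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$.

Let $f$ be a Hilbert newform of parallel weight two, trivial central character and level $\gn$ prime to $p$. Let $a_v\in\cO$ be its Hecke eigenvalues and $\rho:G_F\to\GL_2(\cO)$ its Galois representation, which has cyclotomic determinant. We assume throughout:
\begin{itemize}
\item[(H1)] $a_v\not\equiv 0,\pm1 \bmod\varpi$ for all $v\mid p$.
\item[(H2)] The image of $\rb$ contains $\SL_2(\Fp)$.
\item[(H3)] The prime-to-$p$ conductor of $\rb$ is $\gn$. If $v^2\mid\gn$, then $q_v^2\not\equiv1\bmod p$ and $H^0(F_v,\ad\rb(1))=0$.
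\item[(H4)] If $d$ is odd, there is a prime $\gr\,\|\,\gn$ with $\gr\nmid D_F$ and $q_\gr^2\not\equiv 1\bmod p$.
\end{itemize}

Let $\Sigma$ be any finite set of primes not dividing $p\gn$. Let $Y_\Sigma$ be the Hilbert modular variety for $\PGL_2$ of level $K_0(\gn\prod_{v\in\Sigma}v^2)$. Let $\gm$ be the ideal generated by $\varpi$, by $T_v-a_v$ for $v$ prime to $p\gn\Sigma$, and by $U_v$ for $v\in\Sigma$. Write $\T_\Sigma$ for the $\cO$-algebra generated by these $T_v$ on $H_d(Y_\Sigma,\cO)_\gm$. This homology group decomposes according to signs $\e\in\{\pm1\}^d$, and $f$ has canonical periods $\Omega_f^\e$, defined up to units.

A \emph{modular symbol} is the image in $Y_\Sigma$ of a product of $d$ geodesics joining two cusps, taken modulo units (see \S\ref{symbols}). A \emph{twist of sign $\e$} is a primitive finite order Hecke character of $F$ with $\chi_\infty=\e$ and conductor prime to $p\gn\Sigma$. A superscript on an $L$-function indicates omitted Euler factors. Our main result is the following.

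\begin{theorem}\label{main}
Let $\e\in\{\pm1\}^d$.
\begin{itemize}
\item[(a)] For every $\delta>0$ there is a twist $\chi$ of sign $\e$ such that
\[0\leq v_p\big(L^\Sigma(f,\chi,1)/\Omega_f^\e\big)<\delta.\]
\item[(b)] The module $H_d(Y_\Sigma,\cO)_\gm^\e$ is free of rank one over $\T_\Sigma$ and is generated by the image of a single modular symbol. The modular symbols span $H_d(Y_\Sigma,\cO)_\gm$ over $\cO$.
\end{itemize}
\end{theorem}

Thus the canonical period can be recovered from the twisted $L$-values. Over $\Q$, Ash and Stevens \cite{AS} proved that some twisted value is a unit. Namikawa \cite{Nam} treated imaginary quadratic fields; see also Kwon \cite{Kwon}. In those cases the cycles are one-dimensional. For $d>1$, Rohrlich's theorem \cite{Roh} provides a nonzero twisted value, which gives information only for $p$ outside an unspecified finite set. That is not enough for Hida theory, where $p$ is fixed. Freeness of the homology was proved under other hypotheses by Dimitrov \cite{Dim09,Dim13}. The new point in (b) is that the modular symbols generate.

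\subsection{Congruences between cusp forms}

Over $\Q$, Vatsal \cite{Vat} showed that congruent eigenforms have congruent special values, and the converse is in \cite{KM}. For Hilbert modular forms, Hirano \cite{Hir} studied Vatsal's direction for Eisenstein congruences. In our setting we obtain both directions.

\begin{theorem}\label{congruence}
Let $g$ and $g'$ be normalized eigenforms with eigenvalues in $\cO$ that occur in $H^d(Y_\Sigma,\cO)_\gm$. Fix $\e$ and $r\geq1$. The following are equivalent.
\begin{itemize}
\item[(i)] The Hecke eigenvalues of $g$ and $g'$ are congruent modulo $\varpi^r$.
\item[(ii)] For some choice of canonical periods, and for all twists $\chi$ of sign $\e$,
\[L(g,\chi,1)/\Omega_g^\e\equiv L(g',\chi,1)/\Omega_{g'}^\e \mod \varpi^r\overline{\Z}_p.\]
\end{itemize}
\end{theorem}

Only primitive characters appear in (ii), so the eigenvalues cannot be read off from Euler factors. This is an integral analogue of a theorem of Luo and Ramakrishnan \cite{LR}.

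\subsection{Crossing components and ramification in Hida families}

Let $\T$ be the component at $\gm$ of the nearly ordinary Hecke algebra with the tame level of $Y_\Sigma$ and trivial central character. Its rigid generic fibre $\cE$ is finite over a weight space $\mathcal W$ of dimension $d$. For each twist $\chi$, the construction of \cite{Dim13} gives a function $\cL(\chi)\in\T\otimes_\cO\overline{\Z}_p$ interpolating the twisted central values. We recall it in \S\ref{families}. Fix $\e$ and let $\chi$ run over the twists of sign $\e$.

\begin{theorem}\label{embedding}
The functions $\cL(\chi)$ have no common zero on $\cE$, and their ratios separate the points of $\cE(\overline{\Q}_p)$. If $\cL(\chi_0)$ does not vanish at $x$, then the ratios $\cL(\chi)/\cL(\chi_0)$ topologically generate the completed local ring of $\cE$ at $x$ over $\overline{\Q}_p$.
\end{theorem}

The point $x$ need not be classical, and its weight need not be a limit of classical weights.

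\begin{corollary}\label{geometry}
\begin{itemize}
\item[(a)] Let $C_1,C_2\subset\cE$ be closed subspaces through $x$, both \'etale at $x$ over the same closed subspace $D\subset\mathcal W$. In the completed local ring of $D$, the ideal of $C_1\cap C_2$ is generated by the differences $\cL(\chi)|_{C_1}-\cL(\chi)|_{C_2}$. In particular, if $D$ is a smooth curve, the intersection multiplicity is the least order of vanishing of these differences.
\item[(b)] Let $C\subset\cE$ be a curve, smooth at $x$ and finite over a smooth curve in $\mathcal W$ with local parameter $z$. The ramification index at $x$ is one more than the largest order of a pole of $d\cL(\chi)/dz$ at $x$.
\end{itemize}
\end{corollary}

\subsection{Further remarks}

Theorem \ref{main} is proved as follows. We choose a CM extension $M/F$ and tame extensions $F'/F$ with group $(\Z/p^n)^2$, such that a suitable Selmer group over $MF'$ has length $O(np^n)$. By Wan's divisibility \cite{Wan} over $F'$, this bounds the valuation of a product of $p^{2n}$ values of $p$-adic $L$-functions. One of the factors must then have very small valuation.

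The difficulty is that Wan's theorem involves a period over $F'$, whereas we need periods over $F$. We therefore use his theorem only after inverting $p$. To recover the power of $p$, we build an integral Rankin--Selberg measure over $F$ that includes the tame variables, and apply Hung's theorem \cite{Hung} on anticyclotomic $\mu$-invariants.

Several of these ideas have precedents. Skinner and Urban \cite{SU} used anticyclotomic $\mu$-invariants to remove powers of $p$. Burungale, Castella and Skinner \cite{BCS} combined this with Wan's theorem over a real quadratic field. Our choice of ramified primes adapts a method of Mazur and Rubin \cite{MR}. Over $\Q$, Kurihara \cite{Kur} linked the main conjecture to the nonvanishing of modular symbols modulo $p$, and Kriz and Nordentoft \cite{KN} treated tame characters of $p$-power order as $p$-adic variables.

We do not prove that some twisted value is a unit. We also do not treat non-ordinary maximal ideals or other central characters. Below, $a\sim b$ means that $a$ and $b$ agree up to a $p$-adic unit.

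\section{Modular Symbols and Periods}

\subsection{The cohomology of Hilbert modular varieties}\label{cohomology}

Let $\A$ be the adeles of $F$. Put $t(y)=\mat y001$ and $n(x)=\mat 1x01$. For a compact open subgroup $K$, let
\[Y(K)=\PGL_2(F)\backslash\PGL_2(\A)/K\cdot\mathrm{PSO}_2(\R)^d.\]
The stabilizers of this orbifold have order prime to $p$, since $p\geq7$ is unramified in $F$. The elements $t(\pm1)$ at the real places give the decomposition by signs. We write $+$ and $-$ for the totally even and totally odd signs.

The cohomology of the boundary vanishes at $\gm$, because $\rb$ is irreducible. As $\rb$ has nonsolvable image, $H^i(Y(K),k)_\gm=0$ for $i\neq d$ by Caraiani and Tamiozzo \cite{CT}. (They work with $\GL_2$ at neat level. Vanishing for $i<d$ descends to $Y(K)$ by Hochschild--Serre, and duality gives the rest.) Hence $H^d(Y(K),\cO)_\gm$ is torsion free. Its dual is $H_d(Y(K),\cO)_\gm$, which agrees with Borel--Moore homology. The cup product, twisted by the Atkin--Lehner involution $w_\Sigma$ at $\Sigma$, is a perfect $\T_\Sigma$-bilinear pairing between the parts of $H^d(Y_\Sigma,\cO)_\gm$ of signs $\e$ and $-\e$.

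The eigenforms occurring in $H^d(Y_\Sigma,\cO)^\e_\gm$ come from the newforms lifting $\rb$ of level dividing $\gn\prod_\Sigma v^2$, by removing the Euler factors at $\Sigma$. Each occurs once, as in \cite[\S4.2]{DDT}. For such a form $g$, let $[g]^\e$ be the $\e$-component of the class of $(2\pi i)^dg(z)dz$. Let $b_g^\e$ generate the $g$-eigenline in $H^d(Y_\Sigma,\cO)^\e_\gm$. The \emph{canonical period} is defined by $[g]^\e=\Omega_g^\e b_g^\e$. The periods of $f$ itself are defined on $Y_\emptyset$.

\subsection{Special values of modular symbols}\label{symbols}

For $g\in\PGL_2(\A_f)$, the map $y\mapsto t(y)g$ induces a proper map $F^\times\backslash\A^\times/U\to Y(K)$ for any small enough open $U\subset\widehat\cO_F^\times$. Each component of the source is a quotient of $\R_{>0}^d$ by a group of units. Oriented by $d^\times y$, it defines a Borel--Moore class of degree $d$. These classes are the modular symbols. Hecke correspondences preserve their span.

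Fix uniformizers $\varpi_v$, with $\varpi_v=p$ for $v\mid p$. For an ideal $\gc=\prod v^{c_v}$, take
\[g=\prod_{v\mid\gc}\mat{\varpi_v^{c_v}}101,\qquad U=\{u\equiv1\bmod\gc\}.\]
The resulting modular symbols $z_\gc(a)$ are indexed by the narrow ray class group $\Cl^+(\gc)$. Put $\theta_\gc=\sum_a z_\gc(a)[a]$. For a twist $\chi$ of conductor $\gc$ and sign $\e$, the class $\theta(\chi)=\chi(\theta_\gc)$ has sign $\e$, and Hecke's integral gives
\begin{equation}\label{birch}
\langle[g]^\e,\theta(\chi)\rangle=u(\chi)L(g,\chi,1).
\end{equation}
Here $u(\chi)$ is independent of $g$. It is a Gauss sum of conductor prime to $p$, times a root of unity and powers of $2$ and $\sqrt{D_F}$, so it is a $p$-adic unit. In particular $L(g,\chi,1)/\Omega_g^\e$ is integral.

Let $\gq$ be prime to $\gc$ and to the level. The cosets defining $T_\gq$ are represented by $t(\varpi_\gq)^{\pm1}$ and by $\mat{\varpi_\gq}u01$ for $u\in(\cO_F/\gq)^\times$. Therefore, under $\Cl^+(\gc\gq)\to\Cl^+(\gc)$,
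\begin{equation}\label{distribution}
\theta_{\gc\gq}\longmapsto(T_\gq-[\gq]-[\gq]^{-1})\theta_\gc.
\end{equation}

\subsection{Congruence numbers}

Let $\lambda:\T_\emptyset\to\cO$ be given by $f$, and let $\eta=\eta(f)$ generate $\lambda(\mathrm{Ann}(\ker\lambda))$. Then $\eta$ times the projector onto $f$ is an element $t_f\in\T_\emptyset$. Put
\[\eta^\e=\eta^\e(f)=b_f^\e\cup b_f^{-\e},\qquad \Omega_f=\pi^{2d}\int_{Y_\emptyset}|f|^2\,dx\,dy.\]
We have
\begin{equation}\label{periods}
\Omega_f^\e\,\Omega_f^{-\e}\,\eta^\e\sim\Omega_f,\qquad \eta^\e\mid\eta.
\end{equation}
The first relation is the computation of $[f]^\e\cup[f]^{-\e}$. For the second, choose an integral class $b$ of sign $\e$ with $b\cup b_f^{-\e}=1$. Then $t_fb\in\cO b_f^\e$ and $t_fb\cup b_f^{-\e}=\eta$.

Let $R_\Sigma$ be the universal ring for deformations of $\rb$ that have cyclotomic determinant, are finite flat above $p$, are unramified outside $p\gn\Sigma$, and are minimally (unipotently) ramified at each $v\,\|\,\gn$. Let $B$ be the definite quaternion algebra of discriminant $\gn^-$, where $\gn^-=1$ for even $d$ and $\gn^-=\gr$ for odd $d$. Let $f_B$ be a primitive $\cO$-valued eigenform on $B$, of Eichler level $\gn/\gn^-$, corresponding to $f$.

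By (H3), the local deformation problems defining $R_\emptyset$ are formally smooth. We may thus use the Taylor--Wiles theorem in the minimal case, in the form due to Diamond and Fujiwara \cite{Dia,Fuj}; see also \cite{Man}.

\begin{theorem}\label{TW}
The map $R_\emptyset\to\T_\emptyset$ is an isomorphism of complete intersections. The $\cO$-valued forms on $B$ of this level and trivial central character, localized at $\gm$, form a free $\T_\emptyset$-module of rank one.
\end{theorem}

Consequently the cotangent module of $R_\emptyset$ at $f$ has the same length as $\cO/\eta$. Also $\langle f_B,f_B\rangle\sim\eta$ for the usual perfect pairing on forms on $B$.

\section{Some Arithmetic Preliminaries}

\subsection{Characters with prescribed local behavior}

Let $\widetilde F$ be the Galois closure of $F/\Q$. Let $\cG$ be the normal subgroup of $G_F$ that fixes the maximal prosolvable extension of $\widetilde F$.

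\begin{lemma}\label{image}
The group $\rb(\cG)$ contains $\SL_2(\Fp)$. On each coset of $\cG$, the function $\det\rb$ is constant and $\tr\rb$ takes at least $p$ values.
\end{lemma}

\begin{proof}
By Dickson's theorem, the projective image of $\rb$ is $\PSL_2(k_0)$ or $\PGL_2(k_0)$ for some finite field $k_0$. The image of $G_{\widetilde F}$ in it is normal and contains a complex conjugation, so it contains $\PSL_2(k_0)$. Taking iterated commutators gives $\rb(\cG)=\SL_2(k_0)$. If $g$ is not scalar, then $\tr(gN)\ne0$ for some nilpotent $N\in M_2(\Fp)$, and $\tr(g(1+aN))$ takes $p$ values as $a$ runs over $\Fp$. The scalar case is clear.
\end{proof}

The next lemma is a form of the Gras--Munnier theorem \cite{GM}. Let $m$ be $2$ or a power of $p$. Let $S_1$ be a finite set of places containing the real ones, with characters $\kappa_v:F_v^\times\to\mu_m$ for $v\in S_1$. Put
\[V=\{x\in F^\times: m\mid\mathrm{ord}_vx\text{ for all }v\notin S_1\},\qquad F_V=F(\mu_m,V^{1/m}).\]
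The field $F_V$ is finite over $F$ and is fixed by $\cG$.

\begin{lemma}\label{characters}
There is $\sigma\in\Gal(F_V/F(\mu_m))$, trivial if all $\kappa_v$ are trivial, with the following property. Let $\gq\notin S_1$ be prime to $m$ and have $\sigma$ as a Frobenius element. Then some Hecke character of order $m$ has components $\kappa_v$ on $S_1$, is unramified outside $S_1\cup\{\gq\}$, and has order $m$ on $\cO_\gq^\times$.
\end{lemma}

\begin{proof}
We have $H^1(F(\mu_m)/F,\mu_m)=0$. So by Kummer theory the character $\prod\kappa_v^{-1}$ of $V/F^{\times m}$ corresponds to an element $\sigma$. The power residue symbol at a suitable prime above $\gq$ is then a character $\kappa_\gq$ of $\cO_\gq^\times$ of order $m$, with $\kappa_\gq\prod\kappa_v=1$ on $V$. This product is a character of $\prod_{v\in S_1}F_v^\times\times\prod_{v\notin S_1}\cO_v^\times$ that is trivial on its intersection with $F^\times\A^{\times m}$. It therefore extends to $\A^\times/F^\times\A^{\times m}$.
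\end{proof}

By Lemmas \ref{image} and \ref{characters} and the Chebotarev theorem, we may fix a CM quadratic extension $M/F$ such that:
\begin{itemize}
\item all primes in $\Sigma$ or dividing $p\gn D_F$ split in $M$, except that $\gr$ is inert when $d$ is odd;
\item exactly one finite prime $\gl$ ramifies in $M$; it is odd, and $a_\gl\not\equiv1+q_\gl\bmod\varpi$.
\end{itemize}
Let $\chi_M$ be the quadratic character of $M/F$, and $\widetilde M$ the Galois closure of $M/\Q$. Let $S$ consist of $\Sigma$ and the primes dividing $p\gn\gl D_F$. Let $S_0$ be the set of primes in $S$ not above $p$. By (H3), (H4) and the choice of $\gl$,
\begin{equation}\label{nonsplit}
H^0(M_w,\rb)=0\quad\text{for $w$ above a prime of $S$ that does not split in $M$.}
\end{equation}

Let $M_\infty$ be the compositum of the cyclotomic $\Z_p$-extension and the anticyclotomic $\Z_p^d$-extension of $M$, and put $\Gamma=\Gal(M_\infty/M)$. Fix $\gp\mid p$. Let $M^-\subset M_\infty$ be the anticyclotomic $\Z_p^{[F_\gp:\Q_p]}$-extension unramified outside $\gp$, with group $\Gamma_\gp$.

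\subsection{Selmer groups}

For $v\mid p$, let $\alpha_v$ be the unit root of $X^2-a_vX+q_v$. Let $W$ be one of $\rho\otimes\Q_p/\Z_p$, $\rb$ and $\rb\otimes\chi_M$. At $v\mid p$ it has an unramified quotient $W^-$ on which Frobenius acts by $\alpha_v$. For a finite set $S'\supset S$ and an extension $E/F$ unramified outside $S'\infty$, put
\[\Sel^{S'}(E,W)=\ker\Big(H^1(G_{E,S'},W)\to\prod_{w\mid p}H^1(E_w,W^-)\Big).\]
Write $\cX^{S'}(E)$ for the Pontryagin dual of $\Sel^{S'}(E,\rho\otimes\Q_p/\Z_p)$.

Our fields $E$ will be abelian pro-$p$ extensions of $F$ or $M$. For these, (H1) and (H2) give $H^0(E,W)=0$ and $H^0(E_w,W^-)=0$. So the condition at $p$ agrees with Greenberg's, and control is exact: for a pro-$p$ extension $E'/E$ of such fields,
\begin{equation}\label{control}
\Sel^{S'}(E',W)^{\Gal(E'/E)}=\Sel^{S'}(E,W),\qquad \cX^{S'}(E)/\varpi=\Sel^{S'}(E,\rb)^\vee.
\end{equation}
For $w\nmid p$ and $W$ finite, local duality and the Euler characteristic formula give $\dim_kH^1(E_w,W)\leq4$. They also show that if $H^0(E_w,W)=0$, then $H^1$ vanishes over $E_w$ and over all its pro-$p$ extensions.

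\subsection{Results from Iwasawa theory}

We quote three theorems, specialized to our situation. The first is \cite[Theorems A and B]{Hung}, which extends work of Vatsal and of Chida and Hsieh.

\begin{theorem}[Hung]\label{hung}
There is $\Theta\in\cO[[\Gamma_\gp]]$, nonzero modulo $\varpi$, such that for each finite order character $\phi$ of conductor $\gp^c\neq1$,
\[\Theta(\phi)^2\sim q_\gp^{c}\,\langle f_B,f_B\rangle\,L(f/M,\phi,1)/\Omega_f.\]
\end{theorem}

The second comes from the method of Bertolini and Darmon, developed over totally real fields by Longo \cite{Longo}. It is \cite[Theorem 1]{Wang}, combined with Theorem \ref{hung}. Wang assumes Ihara's lemma; this assumption was removed by Xie \cite{Xie}, and the lemma was proved for large image in \cite{MS}. The remaining conditions, on the image, on ramification and on the $a_v$ for $v\mid p$, follow from (H1)--(H3).

\begin{theorem}[Longo, Wang, Xie]\label{euler}
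Consider the classes in $\Sel^S(M^-,\rho\otimes\Q_p/\Z_p)$ that are locally trivial away from $p$. The dual of this group is a torsion $\cO[[\Gamma_\gp]]$-module with $\mu$-invariant zero.
\end{theorem}

The third is \cite[Theorem 3]{Wan}, with the $p$-adic $L$-function of \cite[\S7.3]{Wan}, applied to the base change of $f$. It is proved there for the Hida family. It specializes to weight two as in \cite[\S3.2]{BCS}, because the Fitting ideal lies in the characteristic ideal and commutes with base change. For a prime $w$ above $v\mid p$ of relative residue degree $j$, put $\alpha_w=\alpha_v^j$.

\begin{theorem}[Wan]\label{wan}
Let $F'/F$ be a finite abelian $p$-extension unramified at $S$. Suppose that all primes of $F'$ dividing $D_{F'}$ split in $M'=MF'$. Let $S'$ consist of $S$ and the primes ramified in $F'/F$. Define $M'_\infty$ and $\Gamma'$ from $M'$ as above. There is $\cR'\in\cO[[\Gamma']][1/p]$ with
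\[\Fitt_{\cO[[\Gamma']]}\cX^{S'}(M'_\infty)\subset\cR'\,\cO[[\Gamma']][1/p].\]
If $\phi$ has finite order and its conductor exponents $c_w$ are sufficiently large for all $w\mid p$, then
\[\cR'(\phi)=c\,\zeta_\phi\,L^{S'}(f/M',\phi,1)\prod_{w\mid p}\big(q_w^{1/2}/\alpha_w\big)^{c_w}.\]
Here $c\neq0$ is independent of $\phi$, and a fixed power of $\zeta_\phi$ lies in $\mu_{p^\infty}$.
\end{theorem}

The factor $\zeta_\phi$ absorbs the normalized Gauss sums, which lie in $\mu_{4p^\infty}$ once $c_w\geq2$. We need no information about $c$. Wan's other hypotheses hold over $F'$. Indeed, $p$ is unramified in $F'$ and the primes above it split in $M'$. The extension $M'/F'$ is ramified above $\gl$. The representation $\rb|_{G_{F'}}$ has large image, is $p$-distinguished, and has the base change of $f$ as a minimal lift. Finally, $\gn^-\cO_{F'}$ is squarefree, $\rb$ is ramified at its prime factors, and their number has the parity of $[F':\Q]$ because $F'/F$ is Galois of odd degree.

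\begin{corollary}\label{mu}
The module $\cX^S(M_\infty)/\varpi$ has nonzero Fitting ideal over $k[[\Gamma]]$.
\end{corollary}

\begin{proof}
By (\ref{control}) it suffices to show that $\Sel^S(M^-,\rb)$ is cotorsion over $k[[\Gamma_\gp]]$. The subgroup of classes that are locally trivial above $S_0$ is cotorsion by Theorem \ref{euler}. The local cohomology above a nonsplit prime of $S_0$ vanishes by (\ref{nonsplit}). A split prime $w$ has infinite decomposition group in $\Gamma_\gp$, since if $w^h=(x)$ then $x/\bar x$ is not a root of unity. So the local cohomology above $w$ is cotorsion as well.
\end{proof}

\subsection{Two lemmas on power series}

For a nonzero power series $A(X)$ with bounded coefficients in a finite extension of $\Q_p$, the Weierstrass preparation theorem shows that $v_p(A(\zeta-1))$ tends to the $\mu$-invariant of $A$ as the order of $\zeta\in\mu_{p^\infty}$ grows. Let $\cO'$ be the ring of integers of a finite extension of $\Q_p$. The first lemma below is in the spirit of \cite{Hida11}. The second varies an argument of \cite[\S3]{KM}.

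\begin{lemma}\label{rigid}
Let $U\neq0$ lie in the fraction field of $\cO'[[X]]$, and let $m\geq1$ and $c\in\overline{\Q}_p^\times$. If $U(\zeta-1)^m\in c\mu_{p^\infty}$ for almost all $\zeta\in\mu_{p^\infty}$, then $U$ is a unit of $\cO'[[X]][1/p]$.
\end{lemma}

\begin{proof}
Enlarge $\cO'$ and replace $U$ by $U^m/c$. Choose an integer $a>1$ in the image of the cyclotomic character of $\cO'[1/p]$. Galois conjugation gives $U(\zeta^a-1)=U(\zeta-1)^a$ for almost all $\zeta$. Hence $U((1+X)^a-1)=U(X)^a$. The substitution is an automorphism of the open disc, so the total number $N$ of zeros and poles of $U$ satisfies $N=aN$.
\end{proof}

\begin{lemma}\label{limit}
Let $0\neq b\in\cO'$ and let $n$ be large in terms of $\cO'$ and $b$. If the values of $\vartheta\in\cO'[\Z/p^n]$ at all nontrivial characters are divisible by $b$, then so is its value at the trivial character.
\end{lemma}

\begin{proof}
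Otherwise, lift counterexamples with $n\to\infty$ to the compact ring $\cO'[[X]]$ and take a limit point $A$. Then $b\nmid A(0)$, but $b\mid A(\zeta-1)$ for all $\zeta\ne1$. The latter condition forces $b\mid A$.
\end{proof}

\section{A $p$-adic $L$-function with Tame Variables}

Let $F'/F$ be a finite abelian $p$-extension with group $\Delta$, ramified only at a finite set $Q$ of primes that lie outside $S$ and split in $M$. We identify a finite order character $(\phi,\chi)$ of $\Gamma\times\Delta$ with the Hecke character $\xi=\phi\cdot(\chi\circ N_{M/F})$ of $M$. The construction below is the Rankin--Selberg method of Hida and Perrin-Riou; compare \cite{Hida91,Dis}. We include it because we need integrality in the variable $\Delta$, with a period that does not depend on $Q$.

\begin{proposition}\label{rankin}
There are a finite extension $\cO'$ of $\cO$ and $\cR_Q\in\cO'[[\Gamma\times\Delta]]$ such that
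\[\cR_Q(\xi)=u\,\zeta_\xi\,\frac{\eta}{\Omega_f}\,L^{pQ}(f/M,\xi,1)\prod_{w\mid p}\gamma_w(\xi).\]
Here $u$ is a $p$-adic unit independent of $\xi$, and $\zeta_\xi\in\mu_{4p^\infty}$. If $\xi_w$ has conductor exponent $c_w>0$, then $\gamma_w(\xi)=(q_w^{1/2}/\alpha_w)^{c_w}$. Otherwise
\[\gamma_w(\xi)=(1-\xi(w)\alpha_w^{-1})(1-\xi(w)^{-1}\alpha_w^{-1})\,L_w(f/M,\xi,1).\]
\end{proposition}

\begin{proof}
We suppress the different of $F$, which contributes only powers of $\sqrt{D_F}$ and values of $\xi$. The Fourier coefficients of a form of parallel weight $j$ are the values $|y|^{-j/2}W(t(y))$ of the finite part of its Whittaker function.

\medskip\noindent\emph{Step 1: two forms of weight one.} Put $\omega=\chi_M\,\xi|_{\A^\times}$. Let $g_\xi$ be the holomorphic vector in the automorphic induction of $\xi$ that is new at $v\nmid pQ$, has Kirillov function $1_{\cO_v^\times}$ at $v\in Q$, and has Kirillov function $\omega_v1_{\cO_v^\times}$ at $v\mid p$. Let $E_\xi$ be the value at $s=1/2$ of the Eisenstein series with section
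\[g\longmapsto|\det g|^s\int_{\A^\times}\Phi((0,a)g)\,\omega(a)|a|^{2s}\,d^\times a.\]
At the real places, $\Phi_v=(x\pm iy)e^{-\pi(x^2+y^2)}$, with the sign that makes $E_\xi$ holomorphic of weight one. At the finite places,
\[\Phi_v(x,y)=\begin{cases}
1_{\cO_v}(x)\,1_{\cO_v}(y)& v\nmid p\gn\gl Q,\\
1_{v^{m_v}\cO_v}(x)\,(\omega_v^{-1}1_{\cO_v^\times})(y)& v\mid\gn\gl Q,\\
(\omega_v^{-1}1_{\cO_v^\times})(x)\,1_{\cO_v}(y)& v\mid p,
\end{cases}\]
where $m_v=\mathrm{ord}_v\gn$ for $v\mid\gn$, and $m_v=2$ for $v\mid\gl Q$. The product $g_\xi E_\xi$ has weight two, trivial central character, and level $K_0(p^c\prod v^{m_v})$ for large $c$. Let $\Tr$ be the trace to level $\gn p^c$, and let $e$ be the ordinary projector. Let $f_\alpha$ be the ordinary stabilization of $f$. We define $\cR_Q(\xi)$ to be $\eta$ times the coefficient of $f_\alpha$ in $e\Tr(g_\xi E_\xi)$.

\medskip\noindent\emph{Step 2: integrality.} The Fourier coefficients of $g_\xi$ are sums of values of $\xi$. Up to a power of $2$ and a fourth root of unity, the nonconstant coefficients of $E_\xi$ are products of the local integrals
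\[\int_{F_v^\times}\widehat\Phi_v(ay,a^{-1})\,\omega_v(a)\,d^\times a,\]
where $\widehat\Phi_v$ is the Fourier transform in the second variable. Each is a finite linear combination of values of $\xi$ with coefficients independent of $\xi$. These coefficients are integers for $v\nmid\gn\gl Q$, and lie in $\Z[1/q_v,\mu_{q_v}]$ for $v\mid\gn\gl Q$.

The coefficients of $g_\xi$ are supported on indices prime to $p$. So we may delete from $E_\xi$ all terms of index not prime to $p$, including the constant terms, without changing $e\Tr(g_\xi E_\xi)$. After this, for each finite quotient $G$ of $\Gamma\times\Delta$, the products $g_\xi E_\xi$ are the specializations of one form with Fourier coefficients in $\cO'[G]$.

By the $q$-expansion principle \cite{DR}, translation by adelic matrices with trivial components at $p\infty$ preserves $p$-integrality. Hence $\Tr$ preserves it, as do $e$ and the Hecke operators. By (H1) and (H3), the ordinary forms of level $\gn p$ that belong to $\gm$ are spanned by stabilizations of newforms of level $\gn$. Projecting to $\gm$, applying $t_f$ and taking the first Fourier coefficient therefore gives an element of $\cO'[G]$ with values $\cR_Q(\xi)$. These elements are compatible as $G$ varies.

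\medskip\noindent\emph{Step 3: unfolding.} Give $K_0(\gn p)$ volume one. Put $w_c=\mat0{-1}{p^c}0$ at the places above $p$, and let $f_\alpha^*$ be the antiholomorphic vector with the same finite part as $f_\alpha$. The adjoint of $U_p$ at level $p$ is $w_1U_pw_1^{-1}$. Thus
\begin{equation}\label{functional}
\cR_Q(\xi)=\eta\prod_{v\mid p}(q_v/\alpha_v)^{c-1}\cdot\frac{\int\Tr(g_\xi E_\xi)\cdot w_cf_\alpha^*}{\int f_\alpha\cdot w_1f_\alpha^*}.
\end{equation}
We have $f_\alpha=\prod_{v\mid p}(1-\alpha_v^{-1}t(\varpi_v^{-1}))f$. So the denominator is the Petersson norm of $f$ times
\[\pm\prod_{v\mid p}\alpha_v(1-\alpha_v^{-2})(1-q_v\alpha_v^{-2}),\]
and this factor is a unit by (H1). The trace multiplies the numerator by an index. We may therefore omit it if we give $K_0(v^2)$ volume one for $v\mid\gl Q$. The numerator then unfolds \cite{Jac} into the product, analytically continued to $s=1/2$, of the integrals
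\[\Psi_v=\int_{N(F_v)\backslash\GL_2(F_v)}W_1(g)\,W_2(t(-1)g)\,\Phi_v((0,1)g)\,|\det g|^{s}\,dg.\]
Here $W_1$ and $W_2$ are the Whittaker functions of $w_cf^*_\alpha$ and $g_\xi$.

At a real place, $\Psi_v=\pm i/4\pi^2$. For $v\nmid p\gn\gl Q$ it is the Euler factor of $L(f/M,\xi,1)$. For $v\mid\gn\gl Q$, the support of $\Phi_v$ reduces $\Psi_v$ to $\int W_1(t(y))W_2(t(-y))|y|^{-1/2}d^\times y$. This is the Euler factor if $v\mid\gn\gl$, and it is $1$ if $v\in Q$.

Finally let $v\mid p$, and let $\nu$ be the unramified character with $\nu(p)=\alpha_vq_v^{-1/2}$. The Kirillov function of $f_\alpha$ is $|y|^{1/2}\nu(y)1_{\cO_v}(y)$. Substitute $gw_c^{-1}$ for $g$. This turns $\Phi_v$ into $\pm1_{p^c\cO_v}(x)(\omega_v^{-1}1_{\cO_v^\times})(y)$, and $K_0(v^c)$ has volume $q_v^{1-c}$. Hence
\begin{align*}
\Psi_v&=\pm q_v^{c/2}q_v^{1-c}\int\nu(y)\,W_2(t(y)w_c^{-1})\,d^\times y\\
&=\pm q_v^{1-c}\alpha_v^c\int\nu(y)\,W_2\big(t(y)\mat01{-1}0\big)\,d^\times y
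\;=\;\pm q_v^{1-c}\alpha_v^c\prod_{w\mid v}\gamma(\tfrac12,\xi_w^{-1}\nu^{-1}).
\end{align*}
The last equality is the local functional equation, since $\int\nu^{-1}\omega_v^{-1}(y)W_2(t(y))\,d^\times y=1$. The Tate factor $\gamma(\frac12,\xi_w^{-1}\nu^{-1})$ equals $\gamma_w(\xi)$ up to a root number. The root number lies in $\mu_{4p^\infty}$, because a ramified character of $p$-power order has $c_w\geq2$. Inserting these values in (\ref{functional}) proves the formula.
\end{proof}

\begin{corollary}\label{analyticmu}
The measure $\cR_\emptyset\in\cO'[[\Gamma]]$, attached to $F'=F$, has nonzero reduction.
\end{corollary}

\begin{proof}
Let $\phi$ be a ramified finite order character of $\Gamma_\gp$. By (H1) and Theorems \ref{TW} and \ref{hung}, we have $\cR_\emptyset(\phi)\sim\Theta(\phi)^2$. These values have arbitrarily small valuation.
\end{proof}

Let $\cR_Q^S$ be the product of $\cR_Q$ with the Euler polynomials in $\cO[[\Gamma\times\Delta]]$ at the primes above $S_0$. It satisfies Proposition \ref{rankin} with $L^{S\cup Q}$ in place of $L^{pQ}$.

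\section{Special Values of Small Valuation}

In this section all implied constants are independent of the integer $n\geq1$.

\subsection{Choosing a $\Z_p$-extension}

Put $W_1=\rb$ and $W_2=\rb\otimes\chi_M$. Let $\Sel_j\subset\Sel^S(F,W_j)$ be the group of classes that are unramified at all primes not above $p$. Let $F^\sharp/F$ be a finite Galois extension over which the $W_j$ and all classes in $\Sel_1$ and $\Sel_2$ become trivial. Fix $\tau_0\in G_F$ that is trivial on $F^\sharp\widetilde M(\mu_{p^\infty})$ and has nontrivial image $\gamma_0\in\Gamma$. Complex conjugation inverts $\gamma_0$.

A nonzero element of $\overline k[[\Gamma]]$ stays nonzero under some surjection $\Gamma\to\Z_p$. Indeed, if $\Gamma$ has rank at least two, its primitive elements $\gamma$ give infinitely many non-associate primes $\gamma-1$. One of these does not divide the element, and we conclude by induction on the rank. We apply this to the product of the reductions of:
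\begin{itemize}
\item $\cR_\emptyset^S$, which is nonzero by Corollary \ref{analyticmu} and because no prime splits completely in $M_\infty$;
\item a nonzero element of the Fitting ideal in Corollary \ref{mu};
\item $\gamma_0-1$, and $\gamma-1$ for one nontrivial inertia element $\gamma$ at each $w\mid p$.
\end{itemize}
We obtain a $\Z_p$-extension $M_\flat\subset M_\infty$ of $M$, whose Iwasawa algebra we write as $\cO[[X]]$. It is ramified at every $w\mid p$, and $\gamma_0$ acts nontrivially on it. The group $\Sel^S(M_\flat,\rb)$ is finite, and the image of $\cR^S_\emptyset$ in $\cO'[[X]]$ has $\mu$-invariant zero.

\subsection{Choosing a tame extension}

\begin{proposition}\label{tame}
For each $n$ there is an extension $F'/F$ with group $\Delta=(\Z/p^n)^2$, ramified exactly at a set $Q$ disjoint from $S$, with the following properties. Put $M'=MF'$.
\begin{itemize}
\item[(a)] The rational primes below $Q$ split completely in $\widetilde M$. We have $M'\cap M_\infty=M$, and $(p^n-1)^2$ characters of $\Delta$ are ramified at every prime of $Q$.
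\item[(b)] The Euler polynomials in $\cO[[X]]$ at the primes of $M$ above $Q$ have $\mu$-invariant zero, and $\dim_k\Sel^{S\cup Q}(M_\flat,\rb)=O(1)$.
\item[(c)] $\dim_k\Sel^{S\cup Q}(M',\rb)=O(p^n)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: primes that detect the Selmer groups.} Let $0\neq c\in\Sel_j$, and put $\cG_0=\cG\cap\ker\rb$. By Lemma \ref{image}, some element of $\cG$ acts on $W_j$ by $-1$, and its image in $G_F/\cG_0$ is central. So $H^1(G_F/\cG_0,W_j)=0$, and $c$ is nonzero on $\cG_0$. By irreducibility, $c(\cG_0)$ spans $W_j$. Take $\tau\in\cG$ with $\rb(\tau)$ unipotent and nontrivial. After multiplying it by an element of $\cG_0$, we have $c(\tau)\notin(\tau-1)W_j$. We may therefore fix elements $\tau_{j,i}$ of this kind for which evaluation gives an isomorphism
\[\Sel_j\xrightarrow{\ \sim\ }\bigoplus_iW_j/(\tau_{j,i}-1)W_j.\]

Fix $b$ such that the image of $\gamma_0$ in $\Gal(M_\flat/M)$ is not a $p^b$-th power. Choose distinct primes $\gq_{j,i}\notin S$ of degree one, with Frobenius $\tau_0\tau_{j,i}$ on the compositum of $F^\sharp\widetilde M(\mu_{p^n})$ and the fixed field of $\Gamma^{p^b}$. Put $Q_j=\{\gq_{j,i}\}_i$. The size of $Q_j$ is independent of $n$, its primes have norm $1$ modulo $p^n$, and
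\begin{equation}\label{localization}
\Sel_j\xrightarrow{\ \sim\ }\bigoplus_{\gq\in Q_j}H^1_{\mathrm{ur}}(F_\gq,W_j).
\end{equation}

\medskip\noindent\emph{Step 2: the extension.} For $j=1,2$, apply Lemma \ref{characters} with $m=p^n$ and $S_1=S\cup Q_1\cup Q_2\cup\infty$. Prescribe components of order $p^n$ that are totally ramified on $Q_j$ and unramified at the other finite primes of $S_1$.

The fields $F_V$ and $\widetilde M(\mu_m)$ are linearly disjoint over $F(\mu_m)$. Indeed, $(\Z/m)^\times$ acts on $\Gal(F_V/F(\mu_m))$ by the cyclotomic character, whereas $\Gal(\widetilde M(\mu_m)/F)=\Gal(\widetilde M/F)\times(\Z/m)^\times$ because $p$ is unramified in $\widetilde M$. So $\sigma$ has a lift that is trivial on $\widetilde M$. By Lemma \ref{image} we may modify the lift by an element of $\cG$ so that $\rb(\sigma)$ does not have the eigenvalue $1$.

Choose a prime $\gq_j'$ of degree one with this Frobenius, with $\gq_1'\neq\gq_2'$. The lemma gives a character $\chi_j$, which cuts out a cyclic extension $F_j$ of degree $p^n$. Put
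\[F'=F_1F_2,\qquad Q=Q_1\cup Q_2\cup\{\gq'_1,\gq'_2\}.\]
The primes of $Q$ have degree one and split in $\widetilde M$. Every nontrivial character of $\Delta$ is ramified at $\gq_1'$ or $\gq_2'$. The character $\chi_1^{a_1}\chi_2^{a_2}$ is ramified at all of $Q$ when $a_1,a_2\neq0$ in $\Z/p^n$. This proves (a).

The primes of $M$ above $Q_1\cup Q_2$ have Frobenius $\gamma_0^{\pm1}$ modulo $\Gamma^{p^b}$. So each has at most $p^b$ primes above it in $M_\flat$, and its Euler polynomial is nonzero in $k[[X]]$. Above $\gq_1'$ and $\gq_2'$ the Euler polynomials are units, and the local cohomology of $\rb$ vanishes over every pro-$p$ extension. Since $\Sel^S(M_\flat,\rb)$ is finite, (b) follows.

\medskip\noindent\emph{Step 3: proof of (c).} Let $N_j\subset\Sel^{S\cup Q}(F_j,W_j)$ be the kernel of localization at all primes above $S_0\cup Q$. We claim that $N_j=0$. As $\Gal(F_j/F)$ is a $p$-group, it suffices to show that its invariants in $N_j$ vanish.

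By (\ref{control}), an invariant class comes from some $c\in\Sel^{S\cup Q}(F,W_j)$. This class is locally zero at $\gq_1'$ and $\gq_2'$. At the other primes of $(S_0\cup Q)\smallsetminus Q_j$ it dies in an unramified extension, so it is unramified there.

The module $W_j$ is its own Tate dual. Unramified classes away from $p$ are orthogonal to each other, and so are classes satisfying our condition at $p$. Global reciprocity therefore gives
\[\sum_{\gq\in Q_j}\langle c,c'\rangle_\gq=0\qquad\text{for all }c'\in\Sel_j.\]
By the surjectivity in (\ref{localization}), $c$ is unramified at $Q_j$ too, so $c\in\Sel_j$. A nonzero unramified class at $\gq\in Q_j$ stays nonzero in a totally ramified extension. Hence $c$ is locally zero at $Q_j$, and $c=0$ by the injectivity in (\ref{localization}). This proves the claim.

Each prime of $S_0\cup Q_1\cup Q_2$ has just one prime above it in $F_j$, and there is no local cohomology above $\gq_1'$ and $\gq_2'$. Thus $\Sel^{S\cup Q}(F_j,W_j)$ has dimension $O(1)$. It is the space of invariants of a cyclic group of order $p^n$ acting on $\Sel^{S\cup Q}(F',W_j)$, which therefore has dimension $O(p^n)$. Summing over $j$ gives (c).
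\end{proof}

\subsection{Bounding the $L$-values}

\begin{proposition}\label{small}
For $n$ large, some character $\chi$ of $\Delta$, ramified at every prime of $Q$, satisfies $v_p(\cR_Q^S(1,\chi))=O(n/p^n)$.
\end{proposition}

\begin{proof}
Let $R_\chi(X)$ be the power series obtained from $\cR_Q^S$ by evaluating at $\chi$ and projecting $\Gamma$ to $\Gal(M_\flat/M)$. Put
\[P=\prod_\chi R_\chi\in\cO'[[X]],\qquad \cX=\cX^{S\cup Q}(M'M_\flat).\]
Then $\cX$ is a module over $\cO[[X]][\Delta]$.

\medskip\noindent\emph{Step 1: $P$ divides $\Fitt_{\cO[[X]]}\cX$.} At finite order characters, $R_1$ agrees up to units with $\cR_\emptyset^S$ times the Euler polynomials above $Q$. So $R_1$ has $\mu$-invariant zero. All the $R_\chi$ are congruent to $R_1$ modulo the maximal ideal of $\overline{\Z}_p$, because $\cR_Q^S$ is integral and $\Delta$ is a $p$-group. Hence $P$ has $\mu$-invariant zero.

Theorem \ref{wan} applies to $F'$ by Proposition \ref{tame}(a). Let $P'$ be the image of $\cR'$ under $\Gamma'\to\Gal(M'M_\flat/M')=\Gal(M_\flat/M)$. By (\ref{control}), $P'$ divides $\Fitt\cX$ after inverting $p$. A character $\phi$ of $\Gal(M_\flat/M)$ of large order is highly ramified at every $w\mid p$, and
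\[L^{S\cup Q}(f/M',\phi\circ N_{M'/M},1)=\prod_\chi L^{S\cup Q}(f/M,\phi\cdot(\chi\circ N_{M/F}),1).\]
Since $M'/M$ is unramified above $p$, the factors at $p$ in Theorem \ref{wan} are the product over $\chi$ of those in Proposition \ref{rankin}. So Lemma \ref{rigid} shows that $P'/P$ is a unit after inverting $p$. As $P$ has $\mu$-invariant zero, it divides $\Fitt\cX$ in $\cO'[[X]]$. (The opposite convention for the action of $\Gamma$ replaces $1+X$ by its inverse and changes nothing below.)

\medskip\noindent\emph{Step 2: a specialization of small length.} By (\ref{control}), Proposition \ref{tame}(b) and Nakayama's lemma, $\cX$ has $O(1)$ generators over $\cO[\Delta]$. By Cayley--Hamilton it is killed by a monic polynomial $G(X)\in\cO[\Delta][X]$ of degree $O(1)$.

The polynomials $\chi(G)$ have $O(p^{2n})$ roots in total. By the pigeonhole principle, there is $x_0\in p\Z_p$ with $v_p(x_0-x)=O(n)$ for each of these roots $x$. Then $v_p(\chi(G)(x_0))=O(n)$ for all $\chi$. Multiplication by $|\Delta|=p^{2n}$ sends the maximal order into $\cO[\Delta]$. Hence $G(x_0)$ divides $p^{O(n)}$ in $\cO[\Delta]$.

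It follows that $\cX/(X-x_0)\cX$ is killed by $p^{O(n)}$. By Proposition \ref{tame}(c) it has $O(p^n)$ generators over $\cO$. So its length is $O(np^n)$.

\medskip\noindent\emph{Step 3.} Specializing Step 1 at $x_0$ gives
\[\sum_\chi v_p(R_\chi(x_0))=O(np^n).\]
Every term is nonnegative. So $v_p(R_\chi(x_0))=O(n/p^n)$ for one of the $(p^n-1)^2$ characters ramified at all of $Q$. For large $n$ this valuation is less than $1$. Since $R_\chi(x_0)\equiv R_\chi(0)\bmod p$, it is also the valuation of $R_\chi(0)=\cR_Q^S(1,\chi)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\noindent\emph{Part (a) for the sign $+$.} Take $\chi$ as in Proposition \ref{small}. It has $p$-power order, so it is totally even, and the factors $1-\chi(v)^{\pm1}\alpha_v^{-1}$ are units by (H1). Proposition \ref{rankin} and (\ref{periods}) give
\[\cR_Q^S(1,\chi)\sim\frac{\eta}{\eta^+}\cdot\frac{L^{S_0}(f,\chi,1)}{\Omega_f^+}\cdot\frac{L^{S_0}(f,\chi\chi_M,1)}{\Omega_f^-}.\]
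All three factors are integral, and the second is an integral multiple of $L^\Sigma(f,\chi,1)/\Omega_f^+$. Letting $n\to\infty$ proves (a) for the sign $+$. It also proves that $\eta^+\sim\eta$.

\medskip\noindent\emph{Part (a) for any sign $\e$.} For $v\nmid p\gn$ put
\[E_v=(q_v-1)\big((q_v+1)^2-a_v^2\big).\]
Apply Lemma \ref{characters} with $m=2$ and $S_1=\infty$. The field $F_V$ is unramified at $p$, so it is disjoint from $F(\mu_p)$. Using Lemma \ref{image}, we find a quadratic twist $\kappa$ of sign $\e$ and odd prime conductor $\gt$, with $q_\gt^2\not\equiv1\bmod p$ and $E_\gt\sim1$. The newform $f'=f\otimes\kappa$ satisfies (H1)--(H4), so the preceding paragraph applies to it.

By Rankin's formula, $\Omega_{f'}\sim E_\gt\Omega_f\sim\Omega_f$. The twisting operator $(\kappa\circ\det)\sum_{a\bmod\gt}\kappa_\gt(a)n(a/\varpi_\gt)$ preserves integral cohomology. It sends $[f]^{\pm\e}$ to a unit multiple of $[f']^\pm$. So $\Omega_{f'}^\pm\sim c^\pm\Omega_f^{\pm\e}$ with $c^\pm\in\cO$, and (\ref{periods}) gives
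\[c^+c^-\eta^+(f')\sim\eta^\e(f).\]
On the other hand, twisting makes $\T_\emptyset$ a quotient of the Hecke algebra of $f'$. Thus
\[\eta^\e(f)\mid\eta(f)\mid\eta(f')\sim\eta^+(f').\]
Hence $c^\pm$ are units and $\eta^\e\sim\eta$. Part (a) for $(f,\e)$ now follows from part (a) for $(f',+)$. The characters obtained have order dividing twice a power of $p$.

\medskip\noindent\emph{Part (b).} We use the numerical criterion of Wiles and Diamond, with part (a) in place of Ihara's lemma. Put $H^\e=H^d(Y_\Sigma,\cO)^\e_\gm$ and
\[b^\e=\prod_{v\in\Sigma}\big(1-a_vq_v^{-1}t(\varpi_v^{-1})+q_v^{-1}t(\varpi_v^{-2})\big)\,b_f^\e\in H^\e.\]
This is an eigenclass for $f$ with its Euler factors at $\Sigma$ removed. By (\ref{birch}) and part (a), some $\langle b^\e,\theta(\chi)\rangle$ is not divisible by $\varpi$. So $\langle b^\e,z\rangle$ is a unit for some modular symbol $z$. In particular $b^\e$ generates its eigenline, and likewise $b^{-\e}$.

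The congruence module of $H^\e$ at $f$ is therefore $\cO/(b^\e\cup w_\Sigma b^{-\e})$. The computation of \cite[\S4.4]{DDT}, which is local at each $v$, gives
\[b^\e\cup w_\Sigma b^{-\e}\sim\eta^\e\prod_{v\in\Sigma}E_v\sim\eta\prod_{v\in\Sigma}E_v.\]
Allowing ramification at $v$ increases the length of the cotangent module at $f$ by at most the length of $H^0(F_v,\ad^0\rho(1)\otimes\Q_p/\Z_p)$, which is that of $\cO/E_v$. By Theorem \ref{TW}, the length of the cotangent module of $R_\Sigma$ is thus at most the length of the congruence module. Moreover $H^\e$ and $\T_\Sigma$ have the same $\cO$-rank. Under these two conditions, \cite[Theorem 2.4]{Dia} says that $R_\Sigma=\T_\Sigma$ is a complete intersection and that $H^\e$ is free of rank one over it.

Since $\T_\Sigma$ is Gorenstein, the dual $H_d(Y_\Sigma,\cO)_\gm^\e$ is also free of rank one. The image of $z$ pairs to a unit with the eigenclass $b^\e$, so it does not lie in $\gm H_d(Y_\Sigma,\cO)_\gm^\e$. It is therefore a generator. The last assertion follows because the span of the modular symbols is stable under the Hecke operators and the sign changes. \qed

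\section{Congruences Between Cusp Forms and Special Values}\label{congruences}

Fix $\e$ and a generator $h$ of $H_d(Y_\Sigma,\cO)_\gm^\e$. Define $\cL_0(\chi)\in\T_\Sigma\otimes\overline{\Z}_p$ by $\theta(\chi)=\cL_0(\chi)h$. For an eigenform $g:\T_\Sigma\to\cO$ we may normalize $b_g^\e$ by $\langle b_g^\e,h\rangle=1$. Then
\begin{equation}\label{values}
g(\cL_0(\chi))=u(\chi)L(g,\chi,1)/\Omega_g^\e.
\end{equation}

Let $A$ be a local $\cO$-algebra with residue field $k$, finite and free over $\cO$. Let $x,y:\T_\Sigma\to A$ be $\cO$-algebra maps, with Galois representations $\rho_x$ and $\rho_y$.

\begin{proposition}\label{detect}
Let $u_1,u_2\in A$. Suppose that $u_1x(\cL_0(\chi))\equiv u_2y(\cL_0(\chi))$ modulo $\varpi^r$ for all twists $\chi$ of sign $\e$. Then for all such $\chi$ and all $\sigma\in\cG$,
\[\big(\tr\rho_x(\sigma)-\tr\rho_y(\sigma)\big)\,u_1x(\cL_0(\chi))\equiv0\mod\varpi^r.\]
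\end{proposition}

\begin{proof}
Let $\gc$ be the conductor of $\chi$, and take $n$ large. Apply Lemma \ref{characters} with $m=p^n$, $S_1=\infty$ and trivial $\kappa_v$. Choose $\gq\nmid\gc p\gn\Sigma$ whose Frobenius agrees with $\sigma$ on $F_V$, under $\chi$, and under $\rho_x$ and $\rho_y$ modulo $\varpi^r$. Since $\sigma\in\cG$, the prime $\gq$ splits in $F_V$ and $\chi(\gq)=1$. So there is a character $\chi'$ of order $p^n$ and conductor $\gq$, totally ramified at $\gq$.

Apply $a\mapsto\chi(a)[\chi'(a)]$ to $\theta_{\gc\gq}$ and take the coefficient of $h$. This gives an element $\vartheta$ of $(\T_\Sigma\otimes\cO[\chi])[\Z/p^n]$. Its values at the nontrivial characters are the $\cL_0(\chi\chi'^{\,a})$ with $a\ne0$, because these twists are primitive of conductor $\gc\gq$. By (\ref{distribution}), its value at the trivial character is $(T_\gq-2)\cL_0(\chi)$.

Apply Lemma \ref{limit} to the coordinates of $u_1x(\vartheta)-u_2y(\vartheta)$ in an $\cO$-basis of $A$. We get
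\[(x(T_\gq)-2)\,u_1x(\cL_0(\chi))\equiv(y(T_\gq)-2)\,u_2y(\cL_0(\chi))\mod\varpi^r.\]
Together with the hypothesis for $\chi$, this is the required congruence.
\end{proof}

\begin{lemma}\label{traces}
If $\tr\rho_x\equiv\tr\rho_y$ modulo $\varpi^r$ on $\cG$, then $x\equiv y$ modulo $\varpi^r$.
\end{lemma}

\begin{proof}
Work over $A/\varpi^r$. The restriction $\rb|_\cG$ is absolutely irreducible. By Carayol's theorem \cite{Car}, we may therefore assume that $\rho_x=\rho_y$ on $\cG$ and that both lift $\rb$. For $g\in G_F$, the matrix $\rho_x(g)^{-1}\rho_y(g)$ commutes with $\rho_x(\cG)$, so it is a scalar. This scalar is residually $1$, and its square is $1$ because the determinants agree. Hence $\rho_x=\rho_y$. The Hecke algebra is generated by traces, so $x=y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{congruence}]
By Theorem \ref{main}(b), all Hecke operators act through $\T_\Sigma$. So (i) says that $g\equiv g'$ modulo $\varpi^r$ as maps $\T_\Sigma\to\cO$. This implies (ii) by (\ref{values}).

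Assume (ii). Then $g(\cL_0(\chi))\equiv u_2\,g'(\cL_0(\chi))$ modulo $\varpi^r$ for a unit $u_2$ independent of $\chi$. By Theorem \ref{main}(a) there is $\chi$ with $v_p(f(\cL_0(\chi)))<v_p(\varpi)$. The same holds for $g$, since $g\equiv f$ modulo $\varpi$. The differences $\tr\rho_g(\sigma)-\tr\rho_{g'}(\sigma)$ lie in $\cO$, so Proposition \ref{detect} shows that they are divisible by $\varpi^r$ for $\sigma\in\cG$. Lemma \ref{traces} gives (i).
\end{proof}

\section{$p$-adic $L$-functions on Hida Families}\label{families}

\subsection{The family of modular symbols}

Let $Y_r$ have the tame level of $Y_\Sigma$, and level at $p$ given by the matrices $\mat abc{a'}$ with $c\equiv0$ and $a\equiv a'$ modulo $p^r$. Enlarge $\gm$ by $U_v-\alpha_v$ for $v\mid p$, and by $t(u)-1$ for $u\in(\cO_F\otimes\Z_p)^\times$. Put
\[H_\infty=\varprojlim_rH_d(Y_r,\cO)_\gm,\qquad\Lambda=\cO[[1+p(\cO_F\otimes\Z_p)]].\]
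The algebra $\T$ is generated over $\Lambda$ by the $T_v$ and by the $U_v$ for $v\mid p$. It acts faithfully on each $H_\infty^\e$.

By Hida's theory \cite{Hida89a,Hida89b}, $\T$ is finite over $\Lambda$ and carries a deformation of $\rb$ with cyclotomic determinant. At $v\mid p$ this deformation is an extension of two characters, and the values of one of them include $U_v$ and the operators $t(u)$. The two characters are residually distinct. By Hensel's lemma, $\T$ is therefore topologically generated over $\cO$ by traces.

\begin{proposition}
The module $H_\infty^\e$ is free of rank one over $\T$.
\end{proposition}

\begin{proof}
Let $Y'$ be the cover of $Y_\Sigma$ of Iwahori level at $p$. The localized homology is concentrated in degree $d$, and its ordinary part at level $K_0(p^r)$ is independent of $r\geq1$. So the coinvariants of $H_\infty$ under the operators $t(u)$ are $H_d(Y',\cO)_\gm$.

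Ordinary stabilization maps $H^d(Y_\Sigma,\cO)_\gm$ to $H^d(Y',\cO)_\gm$. Its composite with the Atkin--Lehner involution and the trace is a Hecke operator congruent to $\prod_{v\mid p}(\alpha_v-\alpha_v^{-1})$, hence a unit. So stabilization is split injective. The two ranks agree, since by (H1) no form belonging to $\gm$ is Steinberg above $p$. Thus stabilization is an isomorphism. By Theorem \ref{main}(b) and Nakayama's lemma, the faithful module $H_\infty^\e$ is cyclic.
\end{proof}

For $r\geq1$ we have $\mat{p^r}101\mat pb01=\mat{p^{r+1}}{1+p^rb}01$. So the pushforward of $\theta_{\gc p^{r+1}}$ to $Y_r$ and to $\Cl^+(\gc p^r)$ is $U_p\theta_{\gc p^r}$. The images of $U_p^{-r}\theta_{\gc p^r}$ therefore define an element
\[\theta^\infty_\gc\in H_\infty[\Cl^+(\gc)],\]
and these elements satisfy (\ref{distribution}). Fix a generator $h_\infty$ of $H_\infty^\e$. For a twist $\chi$ of sign $\e$ and conductor $\gc$, define $\cL(\chi)$ by $\chi(\theta_\gc^\infty)=\cL(\chi)h_\infty$. Pairing with the ordinary stabilization of $b^\e$ gives, at the point $f$,
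\begin{equation}\label{interpolation}
f(\cL(\chi))\sim\prod_{v\mid p}(1-\chi(v)\alpha_v^{-1})(1-\chi(v)^{-1}\alpha_v^{-1})\cdot\frac{L^\Sigma(f,\chi,1)}{\Omega_f^\e}.
\end{equation}

The proofs of Proposition \ref{detect} and Lemma \ref{traces} use only (\ref{distribution}), the fixed determinant, and generation by traces. They therefore hold with $(\T,\cL)$ in place of $(\T_\Sigma,\cL_0)$.

\subsection{Proof of Theorem \ref{embedding}}

Let $x:\T\to\overline{\Z}_p$ be a point, and let $\delta>0$ be the least valuation on $x(\gm)$. Choose $\chi_0$ as in Theorem \ref{main}(a), of order dividing twice a power of $p$. The factors at $p$ in (\ref{interpolation}) are then units, so $v_p(f(\cL(\chi_0)))<\delta$. The difference $x(\cL(\chi_0))-f(\cL(\chi_0))$ has valuation at least $\delta$. Hence $x(\cL(\chi_0))\neq0$.

Now let $x$ and $y$ be continuous $\cO$-algebra maps from $\T$ to a local Artinian $\overline{\Q}_p$-algebra of finite dimension. Suppose that $x(\cL(\chi))=u\,y(\cL(\chi))$ for all $\chi$, with $u$ independent of $\chi$. We claim that $x=y$.

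After enlarging $\cO$, we may assume that $x$, $y$ and $u$ are defined over a finite local $\cO[1/p]$-algebra with residue field $\cO[1/p]$. For large $b$, the images of $x$ and $y$ and the element $p^bu$ generate an algebra $A$ as in \S\ref{congruences}. Apply Proposition \ref{detect} with $u_1=p^b$, $u_2=p^bu$ and all $r$. It gives
\[\big(\tr\rho_x(\sigma)-\tr\rho_y(\sigma)\big)\,x(\cL(\chi))=0\qquad\text{for all $\chi$ and all }\sigma\in\cG.\]
By the first paragraph, some $x(\cL(\chi))$ is invertible in the Artinian algebra. So the traces agree on $\cG$, and $x=y$ by Lemma \ref{traces}.

For the algebra $\overline{\Q}_p$, the claim says that the ratios separate points. For the dual numbers, it says that no nonzero tangent vector at $x$ kills all the ratios $\cL(\chi)/\cL(\chi_0)$. Their differentials therefore span the cotangent space, so they topologically generate the completed local ring. \qed

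\subsection{Crossing components and ramification}

\begin{proof}[Proof of Corollary \ref{geometry}]
By Theorem \ref{embedding}, the functions $\cL(\chi)$ topologically generate the completed local ring $\widehat\cO_{\cE,x}$.

In (a), restriction to $C_1$ and $C_2$ gives two surjections $x_1,x_2$ from $\widehat\cO_{\cE,x}$ to the completed local ring of $D$. They agree on functions coming from $\mathcal W$. So the ideal of $C_1\cap C_2$ is generated by the elements $x_1(a)-x_2(a)$. It suffices to let $a$ run over topological generators, and we take the $\cL(\chi)$.

In (b), let $y$ be a local parameter of $C$ at $x$, and let $e$ be the ramification index. Then $dz/dy$ vanishes to order $e-1$. So each $d\cL(\chi)/dz$ has a pole of order at most $e-1$, with equality exactly when $d\cL(\chi)/dy$ is nonzero at $x$. This happens for some $\chi$, because the $\cL(\chi)$ topologically generate $\overline{\Q}_p[[y]]$.
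\end{proof}

\end{document}
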